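\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{\mathbb{R}}
\def\tr{\operatorname{tr}}
\def\div{\operatorname{div}}
\def\MM{\mathbf{M}}
\def\bg{\mathbf{g}}
\def\cP{\mathcal{P}}
\def\cF{\mathcal{F}}

\title[The Penrose property and null lines]{The Penrose property and null lines in asymptotically flat spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Minkowski spacetime contains pairs of observers who can never exchange a signal, and it contains achronal light rays.
Penrose noticed that the first phenomenon disappears in the far region of Schwarzschild spacetime.
Galloway showed that the second one singles out Minkowski spacetime among asymptotically simple vacuum spacetimes.
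We prove that each of them singles out Minkowski spacetime among all null complete, asymptotically flat $4$-dimensional spacetimes obeying the dominant energy condition.
The matter is arbitrary, no conformal compactification is needed, and the decay may be too slow for the mass to exist.
A second version of the theorem allows black holes.
The proof is based on a spacetime harmonic function in a slab and on the Liouville argument of Hirsch--Zhang.
\end{abstract}

\maketitle

\section{Introduction}

Light that passes an isolated gravitating system is delayed, and this delay is reflected in the global causal structure.
We describe such a system by an \emph{asymptotically flat spacetime}.
This is a smooth, connected, globally hyperbolic $4$-dimensional spacetime $(\MM,\bg)$ with a smooth spacelike Cauchy surface $M$ whose metric $g$ and second fundamental form $k$ decay at infinity.

To be specific, the complement of a compact subset of $M$ is a finite, nonempty union of ends.
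Each end is diffeomorphic to the exterior of a ball in $\R^3$, and in these coordinates
\begin{equation}\label{AF}
g_{ij}-\delta_{ij}=O_2(r^{-\tau}),\qquad k_{ij}=O_1(r^{-1-\tau})
\end{equation}
for some $\tau>0$.
Here $f=O_m(r^\beta)$ means that $|\partial^lf|=O(r^{\beta-l})$ for $l\le m$.
We may assume $\tau<1$.
No decay is imposed away from $M$.
The \emph{dominant energy condition} (DEC) requires the Einstein tensor to satisfy $G(V,W)\ge0$ for all future causal vectors $V,W$.
A \emph{null line} is an inextendible achronal null geodesic.
A \emph{future null ray} is an achronal null geodesic that starts at a point and is future inextendible, and past null rays are defined dually.

\medskip

The basic rigidity result for null lines is due to Galloway \cite[Theorem IV.3]{Galloway}:

\begin{theorem}\label{T:Galloway}
An asymptotically simple $4$-dimensional vacuum spacetime that contains a null line is isometric to Minkowski spacetime.
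\end{theorem}

Its proof combines the null splitting theorem with a uniqueness argument for the conformal Einstein equations.
It therefore needs a smooth null infinity as well as field equations.
Galloway--Solis \cite{GallowaySolis} treated certain matter models in the de Sitter setting.
Recently, Paternain--Woolgar \cite{PW} obtained rigidity under the null energy condition from hypotheses on the travel times of null geodesics to a conformal boundary.

A stronger statement than the absence of null lines goes back to Penrose \cite{Penrose}.
We say that $(\MM,\bg)$ has the \emph{Penrose property} if
\[
I^+(\gamma_-)\cap I^-(\gamma_+)\neq\varnothing
\]
for any two inextendible causal curves $\gamma_-,\gamma_+$.
In Minkowski spacetime this fails for two observers who accelerate uniformly in opposite directions.
Penrose showed that it holds for observers in the far region of Schwarzschild spacetime.
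Cameron--Dunajski \cite{CD} extended this to Kerr spacetime and found that it fails in higher dimensional Schwarzschild spacetimes.
The relation between null lines and the sign of the mass is studied in \cite{PSW,CG}.

These works compute the time delay from an expansion of the spacetime metric near infinity.
In general there is no such expansion.
Carlotto--Schoen \cite{CS} constructed nontrivial vacuum data that are exactly flat on a half-space, and the stability of Minkowski spacetime is known for data that decay too slowly to have a mass, see \cite{Shen}.
To our knowledge, it has been open whether the Penrose property, or even the absence of null lines, holds for every complete isolated system other than Minkowski spacetime.

\medskip

We answer both questions affirmatively.

\begin{theorem}\label{T:main}
Let $(\MM,\bg)$ be a null geodesically complete, asymptotically flat spacetime satisfying the DEC.
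Then either $(\MM,\bg)$ has the Penrose property, or it is isometric to Minkowski spacetime $\R^{3,1}$.
\end{theorem}

\begin{corollary}\label{C:lines}
Let $(\MM,\bg)$ be as in Theorem \ref{T:main} and not isometric to $\R^{3,1}$.
Then it contains no null line.
Moreover, for each compact set $K$ there is a compact set $K'$ such that every achronal null geodesic segment with both endpoints outside $K'$ avoids $K$.
\end{corollary}

Compared with Theorem \ref{T:Galloway}, the vacuum equations are replaced by the DEC, and asymptotic simplicity is replaced by null completeness and a condition on one Cauchy surface.
The second assertion is the time delay theorem of Gao--Wald \cite{GW}, here without their null generic condition.

Theorem \ref{T:main} follows from a result that also covers gravitational collapse.

\begin{theorem}\label{T:general}
Let $(\MM,\bg)$ be an asymptotically flat spacetime satisfying the DEC, and suppose that $M$ is simply connected and has one end.
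Let $\gamma_\pm$ be inextendible causal curves, and set $\cP=I^-(\gamma_+)$ and $\cF=I^+(\gamma_-)$.
Assume that
\begin{enumerate}
\item[(i)] $\cP\cap M$ and $\cF\cap M$ are unbounded,
\item[(ii)] all future null rays in $\overline{\cP}$ and all past null rays in $\overline{\cF}$ are complete.
\end{enumerate}
If $\cP\cap\cF=\varnothing$, then $(\MM,\bg)$ is isometric to an open subset of $\R^{3,1}$.
\end{theorem}

Condition (ii) is a form of weak cosmic censorship.
It places no restriction on singularities inside a black hole that $\gamma_+$ does not enter.

Some completeness is necessary in Corollary \ref{C:lines}, because the radial null geodesics of the Kruskal spacetime are null lines.
The dimension matters as well.
For $N\ge6$, add the term $b(t-z)(1+|y|^2)^{(3-N)/2}(dt-dz)^2$ to the Minkowski metric on $\R_t\times\R_z\times\R^{N-1}_y$, where $b\ge0$ is a small bump function.
The resulting pp-wave is complete and globally hyperbolic, satisfies the DEC and \eqref{AF} with $\tau=N-5$, and is ruled by null lines.

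\medskip

The proof has two parts.
In the first part we construct a marginally outer trapped plane between $\cF$ and $\cP$.
The focusing of null geodesics then shows that every compact subset of $M$ lies in a slab bounded by two disjoint marginally outer trapped planes.
This part borrows ideas from Schoen--Yau \cite{SY}, from the work on complete stable surfaces in \cite{Carlotto,CCE}, and from the half-space theorem of Hoffman--Meeks \cite{HM}.
In the second part we apply the integral formula of Hirsch--Kazaras--Khuri \cite{HKK} to a spacetime harmonic function in the slab.
No mass term appears, and the level sets turn out to be flat.
We conclude with the idea that Hirsch--Zhang \cite{HZ} introduced for the equality case of the positive mass theorem: on each flat level set the remaining curvature is the Hessian of a subharmonic function, and Liouville's theorem forces it to vanish.
Two technical statements about marginally outer trapped surfaces are proved in Appendices \ref{A:stable} and \ref{B:graphs}.

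\section{Preliminaries}

Let $D$ and $\nabla$ be the connections of $\bg$ and $g$, let $n$ be the future unit normal of $M$, and let $k(X,Y)=\langle D_Xn,Y\rangle$.
The DEC implies the null energy condition.
It also implies $\mu\ge|J|$, where $\mu=G(n,n)$ and $J=G(n,\cdot)|_{TM}=\div(k-(\tr k)g)$.

For a surface $\Sigma\subset M$ with unit normal $\nu$, we write $h(X,Y)=\langle\nabla_X\nu,Y\rangle$ and
\[
\chi=h+k|_{T\Sigma},\qquad \theta=\tr_\Sigma\chi .
\]
These are the null second fundamental form and the expansion of $n+\nu$.
The surface is a \emph{marginally outer trapped surface} (MOTS) if $\theta=0$.
Reversing the time orientation and the direction of $\nu$ interchanges $\cP$ and $\cF$ and changes the sign of $\theta$.
We refer to this as time duality.

Let $K$ denote the Gaussian curvature.
We call a MOTS \emph{stable} if
\begin{equation}\label{stable}
\int_\Sigma\Big(\mu+J(\nu)+\tfrac12|\chi|^2\Big)f^2\le\int_\Sigma\big(|\nabla^\Sigma f|^2+Kf^2\big)
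\end{equation}
for all $f$ with compact support in the interior of $\Sigma$.
The variation of $\theta$ in the direction $f\nu$ is $Lf$, where $L$ equals $-\Delta_\Sigma$ up to terms of lower order.
By Galloway--Schoen \cite{GS}, inequality \eqref{stable} holds if the principal Dirichlet eigenvalue of $L$ is nonnegative on every smooth compact domain in $\Sigma$.

\medskip

We use three known results.
The first is the null splitting theorem \cite[Theorem IV.1 and Remark IV.2]{Galloway}.

\begin{theorem}\label{T:splitting}
Let $\gamma$ be a null line in a spacetime satisfying the null energy condition.
Suppose that the generators of $\partial I^-(\gamma)$ are future complete and those of $\partial I^+(\gamma)$ are past complete.
Then the components of $\partial I^-(\gamma)$ and $\partial I^+(\gamma)$ containing $\gamma$ coincide and form a smooth, closed, totally geodesic null hypersurface.
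\end{theorem}

The second is the solution of the Plateau problem for MOTS by Eichmair \cite{Eichmair}, see also \cite{EM,EHLS}.

\begin{theorem}\label{T:Plateau}
Let $U$ be a smooth, compact, connected domain in a $3$-dimensional initial data set, and assume that the outer mean curvature of $\partial U$ exceeds $|\tr_{\partial U}k|$.
Let $V\subset\partial U$ be a smooth compact domain with $\partial V\ne\varnothing$.
Then there is a compact embedded stable MOTS in $U$ with boundary $\partial V$, which together with $V$ bounds a region $W$, with $\nu$ pointing out of $W$.
The boundary of $W$ is almost minimizing in the interior of $U$, with a constant depending only on $\sup|k|$.
\end{theorem}

We only need the almost minimizing property through the compactness theorem of \cite{Eichmair}.
If the domains $U_j$ exhaust $M$ and the tensors $k_j$ are uniformly bounded and converge locally smoothly to $k$, then a subsequence of the regions $W_j$ converges to a region $W$.
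Moreover, $\partial W_j$ converges locally smoothly, with multiplicity one, to the properly embedded surface $\partial W$.

The third result is the integral formula \cite[Proposition 3.2]{HKK}.
A function $u$ is \emph{spacetime harmonic} if $\Delta u=-(\tr k)|\nabla u|$.
By \cite[Section 4]{HKK}, the Dirichlet problem for this equation has a $C^{2,\alpha}$ solution on smooth compact domains with smooth boundary values.

\begin{theorem}\label{T:HKK}
Let $u\in C^{2,\alpha}(U)$ be spacetime harmonic on a compact oriented domain $U$ with piecewise smooth boundary and outer normal $\upsilon$.
Then almost every value of $u$ is regular, and with $\nu=\nabla u/|\nabla u|$,
\begin{multline*}
\int_\R\int_{\{u=t\}}\left(\frac{|\nabla^2u+k|\nabla u||^2}{2|\nabla u|^2}+\mu+J(\nu)-K\right)dA\,dt\\
\le\int_{\partial U\cap\{\nabla u\ne0\}}\big(\partial_\upsilon|\nabla u|+k(\nabla u,\upsilon)\big)\,dA .
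\end{multline*}
\end{theorem}

The next lemma turns conditions (i) and (ii) into a statement about the initial data.
It is a variant of the classical argument that trapped surfaces are invisible from infinity \cite[Section 9.2]{HE}.

\begin{lemma}\label{L:cap}
Assume that $\cP$ satisfies {\rm(i)} and {\rm(ii)}.
Let $B\subset M$ be compact, and suppose that $B$ is a smooth domain near each point of $\partial B\cap\cP$.
If the expansion with respect to the outer normal satisfies $\theta\le-c<0$ on $\partial B\cap\cP$, then $B\cap\cP=\varnothing$.
\end{lemma}

\begin{proof}
Suppose that $B$ meets $\cP$.
Then $\gamma_+$ eventually lies in $I^+(B)$.
Let $T$ be a Cauchy time function and let $j>\max_BT$.
The sets $K_j=J^+(B)\cap\{T\le j\}$ and $J^-(K_j)\cap M$ are compact.
By (i), there is a point of $\cP\cap M$ outside $J^-(K_j)$.
It does not belong to $J^+(B)$, and we can join it to a point of $\gamma_+\cap I^+(B)$ by a future timelike curve.
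This curve avoids $K_j$, so it crosses $\partial J^+(B)$ at a point $q_j\in\cP$ with $T(q_j)>j$.

Since $J^+(B)$ is closed, there is a null geodesic $\sigma_j\subset J^+(B)\setminus I^+(B)$ from a point $x_j\in B$ to $q_j$.
As $\cP$ is a past set, $\sigma_j\subset\cP$.
Because $q_j\notin I^+(B)$, the point $x_j$ lies on $\partial B$, the initial velocity of $\sigma_j$ can be normalized to $n+\nu$, and there is no focal point of $\partial B$ before $q_j$.
By the Raychaudhuri equation, the affine length of $\sigma_j$ is at most $2/c$.

Along a subsequence the initial velocities converge.
Let $\sigma$ be the future inextendible geodesic with the limiting velocity.
Since $T(q_j)\to\infty$, each compact segment of $\sigma$ is a limit of initial segments of the $\sigma_j$.
Hence $\sigma$ is a future null ray in $\overline\cP$ of affine length at most $2/c$.
This contradicts (ii).
\end{proof}

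\section{Proofs of Theorems \ref{T:main} and \ref{T:general}}

Until the end of the proof of Theorem \ref{T:general}, we assume its hypotheses, including $\cP\cap\cF=\varnothing$.
The set $\cP\cap M$ is connected.
Indeed, it is an increasing union of sets $I^-(q)\cap M$ with $q\in\gamma_+$, and each of these is the projection of the connected set $I^-(q)\cap J^+(M)$ along a timelike vector field.
Likewise, $\cF\cap M$ is connected.

We write the coordinates of the end as $(x,x_3)\in\R^2\times\R$ and set $\rho=|x|$ and $\langle x\rangle=(1+\rho^2)^{1/2}$.
Graphs over $\R^2$ always carry the upward normal.
The following two propositions are proved in the appendices.

\begin{proposition}\label{P:planar}
Let $\Sigma\subset M$ be a connected, noncompact, properly embedded stable MOTS without boundary.
After a rotation of the coordinates, $\Sigma$ agrees outside a compact set with a single graph $x_3=w(x)$, where $w=O_2(\rho^{1-\tau})$.
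\end{proposition}

Fix a smooth function $\zeta:\R^2\to[0,1]$ that vanishes for $\rho\le\frac12$ and equals $1$ for $\rho\ge1$.

\begin{proposition}\label{P:graphs}
Suppose that the graph of $w=O_2(\rho^{1-\tau})$ over the exterior of a disc is a MOTS.
For every sufficiently large $s$ and all sufficiently small $\lambda\ge0$, there is a smooth function
\[
v(x)=s+\zeta(x/s)w(x)+a\log\langle x/s\rangle+\eta(x),\qquad x\in\R^2,
\]
with the following properties.
\begin{enumerate}
\item[(a)] The constant $a$ depends continuously on $\lambda$. Moreover, $|\eta|\le s/4$, $\eta=O_1(\rho^{-\tau/2})$, and $\{x_3\ge v\}\subset\{r\ge s/4\}$.
\item[(b)] The graph of $v$ has $\theta=0$ if $\lambda=0$, and $\theta<0$ if $\lambda>0$.
\item[(c)] $|\partial^2v(x)|+\rho^{1/2}[\partial^2v]_{1/2,B(x,\rho/4)}=O(\rho^{-1-\tau})$.
\end{enumerate}
\end{proposition}

In the next two lemmas we construct the slabs.

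\begin{lemma}\label{L:separate}
There is a connected, noncompact, properly embedded stable MOTS $\Sigma$ that divides $M$ into two open sets $M_-\supset\cF\cap M$ and $M_+\supset\cP\cap M$, with $\nu$ pointing into $M_+$.
\end{lemma}

\begin{proof}
Since $M$ is simply connected, every connected, properly embedded surface without boundary divides it into two parts.
If these contain $\cF\cap M$ and $\cP\cap M$ respectively, then the surface is noncompact by (i).

\emph{Case 1: the closures of $\cF\cap M$ and $\cP\cap M$ are disjoint.}
Choose a smooth function $\beta:M\to[-1,1]$ that equals $1$ on $\cF\cap M$ and $-1$ on $\cP\cap M$.
Set $k_j=k-\frac{\beta}{2j}g$, so that a MOTS for $(g,k_j)$ has $\theta=\beta/j$ with respect to $(g,k)$.
Let $U_j$ be the compact domain bounded by the coordinate sphere $S_j=\{r=j\}$.
For large $j$, this sphere meets both $\cF$ and $\cP$.
Let $V_j=S_j\cap\{\beta\ge c_j\}$, where $c_j\in(-1,1)$ is a regular value of $\beta|_{S_j}$.
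The mean curvature of $S_j$ is $(2+o(1))/j$, while $|\tr_{S_j}k_j|\le(1+o(1))/j$.
Hence Theorem \ref{T:Plateau} applies to $(g,k_j)$ and yields a region $W_j$.

As $V_j$ avoids $\cP$, we have $\theta=-1/j$ on $\partial W_j\cap\cP$.
Lemma \ref{L:cap} shows that $\overline{W_j}$ avoids $\cP$.
By time duality, $\overline{U_j\setminus W_j}$ avoids $\cF$.
In the limit we obtain a region $W$ that contains $\cF\cap M$ in its interior and avoids $\cP$, and whose boundary is a properly embedded stable MOTS for $(g,k)$.
A transversal path from $\cF\cap M$ to $\cP\cap M$ has intersection number $+1$ with $\partial W$.
It therefore has intersection number $+1$ with some component $\Sigma$, which is the required surface.

\emph{Case 2: the closures have a common point $z$.}
By the limit curve theorem, there is a future inextendible causal curve from $z$ in $\overline\cP$ and a past inextendible one in $\overline\cF$.
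Their union $\gamma$ is achronal.
Otherwise a point of $\overline\cF$ would lie in the chronological past of a point of $\overline\cP$, and $\cF\cap\cP$ would be nonempty.
Thus $\gamma$ is a null line with $I^-(\gamma)\subset\cP$ and $I^+(\gamma)\subset\cF$.

By (ii) and Theorem \ref{T:splitting}, $\gamma$ lies in a connected, closed, totally geodesic null hypersurface $\mathcal N\subset\overline\cP\cap\overline\cF$.
In particular, $\mathcal N$ avoids $\cP\cup\cF$.
Each generator of $\mathcal N$ meets $M$ exactly once, so $\Sigma=\mathcal N\cap M$ is connected.
Choose $\nu$ such that $n+\nu$ is tangent to $\mathcal N$.
Then $\chi=0$.
Points of $M$ just ahead of $\Sigma$ lie in $I^-(\mathcal N)\subset\cP$, and points just behind it lie in $\cF$.
Hence $\Sigma$ divides $M$ as required.

Suppose that $\Sigma$ is not stable.
Then $L$ has a negative principal Dirichlet eigenvalue on a smooth compact domain $\Sigma'\subset\Sigma$, with eigenfunction $\varphi\ge0$.
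By Hopf's lemma, $L(\varphi^2)=-2|\nabla^\Sigma\varphi|^2<0$ on $\partial\Sigma'$.
So for small $\delta>0$, the function $f=\varphi+\delta\varphi^2$ satisfies $Lf<0$ on $\Sigma'$, including its boundary.
For small $\varepsilon>0$, the normal graph of $\varepsilon f$ has $\theta<0$.
The compact region between $\Sigma'$ and this graph meets $\cP$, which contradicts Lemma \ref{L:cap}.
\end{proof}

We apply Proposition \ref{P:planar} to this surface and keep the resulting coordinates and the function $w$.

\begin{lemma}\label{L:slab}
Every compact subset of $M$ lies in the interior of a slab
\[
\Omega=M\setminus\big(\{x_3>v_+\}\cup\{x_3<v_-\}\big)
\]
bounded by two entire MOTS graphs in the end.
The functions $v_\pm$ are $O_2(\rho^{1-\tau})$ and satisfy {\rm(c)}, and $d=v_+-v_-$ satisfies
\begin{equation}\label{width}
d\ge1,\qquad d=O(\log\rho),\qquad |\partial d|/d=o(\rho^{-1}).
\end{equation}
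\end{lemma}

\begin{proof}
Take $s$ so large that $M\setminus\{r\ge s/4\}$ contains the given compact set and meets both $\cP$ and $\cF$.
Let $v_+$ be the function from Proposition \ref{P:graphs} with $\lambda=0$, and denote its logarithmic coefficient by $a_+$.

We claim that $a_+\ge0$.
Otherwise, for small $\lambda>0$ we obtain a graph $v$ with $\theta<0$ and $a<0$.
Then $v-w\to-\infty$, so
\[
B=\overline{M_+}\setminus\{x_3>v\}
\]
is compact.
Its boundary consists of a part of $\Sigma$, which avoids $\cP$, and a compact part of the graph of $v$.
By (a), the set $B$ meets $\cP$.
This contradicts Lemma \ref{L:cap}.

By time duality, combined with the reflection $x_3\mapsto-x_3$, there is also a MOTS graph
$v_-=-s+\zeta(x/s)w+a_-\log\langle x/s\rangle+\eta_-$ with $a_-\le0$.
Consequently,
\[
d=2s+(a_+-a_-)\log\langle x/s\rangle+\eta_+-\eta_-,\qquad a_+-a_-\ge0 .
\]
This gives \eqref{width}.
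Indeed, $|\partial d|/d$ is $O(\rho^{-1-\tau/2})$ if $a_+=a_-$, and $O((\rho\log\rho)^{-1})$ otherwise.
\end{proof}

Fix such a slab $\Omega$.
We now construct a spacetime harmonic function on it and show that its level sets are flat.

\begin{lemma}\label{L:u}
There is a spacetime harmonic function $u:\Omega\to[0,1]$ with $u=0$ on the graph of $v_-$ and $u=1$ on the graph of $v_+$ such that, as $\rho\to\infty$,
\begin{equation}\label{uasym}
\nabla u=\frac{\partial_3+o(1)}{d},\qquad |\nabla^2u|=o\Big(\frac1{\rho d}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $u_0:\Omega\to[0,1]$ be a smooth function with the required boundary values that equals $(x_3-v_-)/d$ for large $\rho$.
Solve the Dirichlet problem with boundary values $u_0$ on an exhaustion of $\Omega$ by smooth compact domains.
By the maximum principle, the solutions take values in $[0,1]$.
By elliptic estimates, a subsequence converges to a solution $u$ on $\Omega$.

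For a point $p\in\Omega$ with large $\rho$, let $\|f\|_p$ be the scale invariant $C^{0,1/2}$ norm of $f$ on $\Omega\cap B(p,d)$.
After rescaling by $1/d$, the metric and the boundary are uniformly controlled in $C^2$ and $C^{2,1/2}$ respectively.
Elliptic estimates therefore give $\|\nabla u\|_p\le C/d$.
By \eqref{AF}, \eqref{width} and (c),
\[
\nabla u_0=\frac{\partial_3+o(1)}d,\qquad
\|\nabla^2u_0\|_p\le\frac Cd\Big(\frac{|\partial d|}{d}+\rho^{-1-\tau}\Big)=o\Big(\frac1{\rho d}\Big).
\]
Hence $z=u-u_0$ vanishes on $\partial\Omega$, satisfies $|z|\le1$, and
\[
\|\Delta z\|_p=\big\|\Delta u_0+(\tr k)|\nabla u|\big\|_p=o\Big(\frac1{\rho d}\Big).
\]

Each of the functions $f=d/\rho$, $f=\rho^{-2}$ and $f=\rho$ satisfies $|\nabla f|=O(f/\rho)$ and $\Delta f=o(f/d^2)$.
Since $\cos u_0>\frac12$, it follows for large $\rho$ that
\[
\Delta(f\cos u_0)=-(1+o(1))\frac{f\cos u_0}{d^2}\le-\frac f{4d^2}.
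\]
Given $\varepsilon>0$, choose $R$ so that this inequality and $|\Delta z|\le\varepsilon/(4\rho d)$ hold for $\rho\ge R$.
For every $\varepsilon'>0$, the maximum principle yields
\[
|z|\le\Big(\frac{\varepsilon d}{\rho}+\frac{2R^2}{\rho^2}+\varepsilon'\rho\Big)\cos u_0\qquad\text{for }\rho\ge R.
\]
Letting $\varepsilon'\to0$, we conclude that $z=o(d/\rho)$.
Schauder estimates at scale $d$ now give $|\nabla z|=o(1/\rho)$ and $|\nabla^2z|=o(1/(\rho d))$.
\end{proof}

\begin{lemma}\label{L:hessian}
The gradient of $u$ vanishes nowhere, and with $\nu=\nabla u/|\nabla u|$ we have
\begin{equation}\label{hessian}
\nabla^2u=-k|\nabla u|,\qquad\mu+J(\nu)=0 .
\end{equation}
Each level set $\Sigma_t=\{u=t\}$ with $0<t<1$ is isometric to $\R^2$.
\end{lemma}

\begin{proof}
We apply Theorem \ref{T:HKK} on $\Omega_R=\Omega\setminus\{\rho>R\}$.
On the two graphs, $\nabla u$ is a positive multiple of the upward normal by Hopf's lemma, and
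\[
\partial_\nu|\nabla u|+k(\nabla u,\nu)=\Delta u-(\tr h)|\nabla u|+k(\nu,\nu)|\nabla u|=-\theta|\nabla u|=0 .
\]
On the cylinder $\rho=R$, the integrand is $o(1/(Rd))$ by \eqref{uasym}.
The cylinder has circumference $O(R)$ and height $d$, so the boundary integral tends to zero.

Let $t\in(0,1)$ be a regular value.
A closed component of $\Sigma_t$ would bound a compact region in $M$.
This region would lie in $\Omega$, since both components of $M\setminus\Omega$ are unbounded.
The maximum principle rules this out.
By \eqref{uasym}, for large $\rho$ the surface $\Sigma_t$ is a single graph with slope $o(1)$ and second derivatives $o(1/\rho)$, uniformly in $t$.
Hence $\Sigma_t\cap\Omega_R$ is connected and has one boundary curve, whose total geodesic curvature is $2\pi+o(1)$.
Its Euler characteristic $e$ is at most $1$, and the Gauss--Bonnet theorem gives
\begin{equation}\label{GB}
\int_{\Sigma_t\cap\Omega_R}K=2\pi(e-1)+o(1)\le o(1).
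\end{equation}
The remaining terms in Theorem \ref{T:HKK} are nonnegative by the DEC.
Letting $R\to\infty$, we obtain \eqref{hessian} wherever $\nabla u\ne0$.
On this set $|\nabla\log|\nabla u||\le|k|$, so it is all of $\Omega$.

Let $e_1,e_2,e_3=\nu$ be a local orthonormal frame and let $e_0=n$.
We write $R(X,Y)=[D_X,D_Y]-D_{[X,Y]}$ for the curvature of $\bg$, and $R_{ijlm}=\langle R(e_i,e_j)e_l,e_m\rangle$.
The first equation in \eqref{hessian} says that the null vector field
\[
\xi=|\nabla u|(n+\nu)
\]
satisfies $D_X\xi=0$ for all $X\in TM$.
Therefore
\begin{equation}\label{parallel}
R_{ij0l}=-R_{ij3l}\qquad\text{for }i,j,l\in\{1,2,3\}.
\end{equation}
We have $\mu=R_{1221}+R_{1331}+R_{2332}$ and $J_j=\sum_{i=1}^3R_{ij0i}$.
Thus \eqref{parallel} yields
\begin{equation}\label{constraints}
\mu+J_3=R_{1221},\qquad J_1=-R_{2132},\qquad J_2=-R_{1231}.
\end{equation}
The level sets have $h=-k|_{T\Sigma_t}$.
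The Gauss equations of $\Sigma_t\subset M\subset\MM$ then give
$K=R_{1221}+\det h-\det k|_{T\Sigma_t}=0$.
By \eqref{GB} we have $e=1$, so $\Sigma_t$ is a complete flat plane.
\end{proof}

The next lemma is the argument of Hirsch--Zhang \cite{HZ}.
We obtain their potential $F$ from the Bianchi identity.

\begin{lemma}\label{L:Liouville}
We have $R(X,Y)=0$ for all $X,Y$ tangent to $\Omega$.
\end{lemma}

\begin{proof}
Since $\mu=-J_3$, the DEC forces $J_1=J_2=0$.
Equations \eqref{parallel} and \eqref{constraints} now show that the endomorphism $R(e_1,e_2)$ vanishes.
By the symmetries of $R$, we also have $R_{a312}=0$, where $a,b$ range over $\{1,2\}$.
It remains to study the symmetric tensor
\[
A_{ab}=|\nabla u|^{-2}R_{a33b},\qquad\tr A=|\nabla u|^{-2}\mu\ge0 .
\]

Fix $\Sigma_t$ with $0<t<1$, choose Cartesian coordinates $y_1,y_2$ on it, and take $e_a=\partial_{y_a}$.
Set $Z=\nabla u/|\nabla u|^2$ and $N_bV=\langle\xi,V\rangle e_b-\langle e_b,V\rangle\xi$.
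By \eqref{parallel},
\[
R(e_a,Z)=A_{a1}N_1+A_{a2}N_2\qquad\text{on }\Sigma_t .
\]
The vector $D_{e_a}e_b=-h_{ab}\nu+k_{ab}n=k_{ab}(n+\nu)$ is a multiple of $\xi$.
Hence $N_1$ and $N_2$ are parallel along $\Sigma_t$.
Extend $e_1,e_2$ locally by the flow of $Z$.
The three fields commute, and $e_1,e_2$ remain tangent to the level sets.
As $R(e_1,e_2)=0$ identically, the second Bianchi identity reduces to
\[
D_{e_1}\big(R(e_2,Z)\big)=D_{e_2}\big(R(e_1,Z)\big),\qquad\text{that is,}\qquad\partial_1A_{2b}=\partial_2A_{1b}.
\]
Since $A$ is symmetric, two applications of the Poincar\'e lemma give a function $F$ on $\R^2$ with $A_{ab}=\partial_a\partial_bF$.
This function is subharmonic.

Near infinity, $\Sigma_t$ is a graph of bounded slope, so $|y|$ is comparable to $\rho$.
The estimate $|\nabla\log|\nabla u||\le|k|=O(\rho^{-1-\tau})$ shows that $|\nabla u|$ has a positive lower bound on $\Sigma_t$.
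By \eqref{AF} and the Gauss equation, $\partial^2F=O(|y|^{-2-\tau})$.
Integrating along rays and circles, we find a constant vector $c$ with $\partial F=c+O(|y|^{-1-\tau})$.
Thus $F-c\cdot y$ is a bounded subharmonic function on $\R^2$.
By Liouville's theorem it is constant, so $A=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:general}]
By Lemmas \ref{L:slab} and \ref{L:Liouville}, the connection $D$ on $T\MM|_M$ is flat.
Since $M$ is simply connected, there is a parallel orthonormal frame.
In this frame the inclusion $TM\to T\MM|_M$ is a closed $\R^{3,1}$-valued $1$-form.
Its primitive is an isometric immersion $M\to\R^{3,1}$ with second fundamental form $k$.

The projection of this immersion to $\R^3$ does not decrease lengths, and $M$ is complete.
So the projection is a covering, and $M$ is an entire spacelike graph.
The time component $n^0$ of its normal satisfies $|\nabla\log n^0|\le|k|$ and is therefore bounded by \eqref{AF}.
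Hence the slope of the graph is bounded away from $1$, and $M$ is a Cauchy surface of $\R^{3,1}$.

We have $\mu=0$, so the DEC gives $G=0$ along $M$.
By the conservation theorem \cite[Section 4.3]{HE}, a divergence-free tensor that satisfies the DEC and vanishes on a Cauchy surface vanishes everywhere.
Thus $\MM$ is a vacuum development of $(M,g,k)$.
By \cite{CBG}, it embeds into the maximal development, which is $\R^{3,1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose that $\cF=I^+(\gamma_-)$ and $\cP=I^-(\gamma_+)$ are disjoint.
Condition (ii) holds by assumption.
The other hypotheses of Theorem \ref{T:general} follow from the argument of Gannon and Lee \cite{Gannon,Lee}, which we recall.

Let $C=\{r\ge R\}$ in one end of $M$, with $R$ large.
Its boundary has $\theta<0$ with respect to the normal pointing out of $C$.
By null completeness and the Raychaudhuri equation, the achronal boundary $\partial J^+(C)$ is the union of $C$ and a compact set.
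Its projection to $M$ along a timelike vector field is therefore open and closed, so it equals $M$.
Consequently, $M\setminus C$ is bounded and $J^+(M)\setminus J^+(C)$ is relatively compact.

The first fact shows that $M$ has one end.
The same argument applies to a lift of $C$ in the universal cover, so $C$ has only one lift and $M$ is simply connected.
The second fact shows that $\gamma_+$ enters $J^+(C)$.
Hence $\overline{\cP}$ meets $C$ for every large $R$.
Since $\partial J^+(C)\setminus C$ is relatively compact, $\gamma_+$ even enters $I^+(C)$, so $\cP\cap M$ is unbounded.
By time duality, $\cF\cap M$ is unbounded too.

By Theorem \ref{T:general} and its proof, $\MM$ is an open subset of $\R^{3,1}$ that contains a Cauchy surface of $\R^{3,1}$.
Every null geodesic of $\R^{3,1}$ meets this surface, so null completeness gives $\MM=\R^{3,1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:lines}]
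A null line $\gamma$ satisfies $I^+(\gamma)\cap I^-(\gamma)=\varnothing$ and thus violates the Penrose property.
If the second assertion failed, there would be achronal null segments through $K$ whose endpoints leave every compact set.
A subsequence would converge to a null line.
\end{proof}

\appendix

\section{Complete stable MOTS}\label{A:stable}

\begin{proof}[Proof of Proposition \ref{P:planar}]
We adapt the arguments of \cite{SY,Carlotto,CCE} to an arbitrary decay rate $\tau>0$.

We first show that $r|h|\to0$.
Consider rescalings of $\Sigma$ under which the data converge to the Euclidean data $(\delta,0)$.
If the second fundamental forms are locally bounded, Schauder estimates for the equation $\theta=0$ give subsequential $C^2$ convergence to a two-sided minimal immersion.
In the limit $\chi=h$ and $K=-\frac12|h|^2$, so \eqref{stable} becomes the usual stability inequality $\int|h|^2f^2\le\int|\nabla f|^2$.

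If $r|h|$ were unbounded, the standard point selection argument would produce a complete, nonflat, two-sided stable minimal surface in $\R^3$.
This contradicts \cite{FCS}.
If $r|h|\ge c>0$ along a sequence of points with $r\to\infty$, rescaling by $1/r$ would produce a nonflat, two-sided stable minimal immersion in $\R^3\setminus\{0\}$ that is complete away from the origin.
No such surface exists \cite{GL,MPR}.
Hence $r|h|\to0$, and the same holds for the Euclidean second fundamental form.

Next we describe the ends, using the Euclidean metric in this paragraph.
The Hessian of $r^2/2$ on $\Sigma$ equals the induced metric up to $o(1)$.
So for large $R$, all critical points of $r$ on $\Sigma\cap\{r\ge R\}$ are nondegenerate minima.
Since $r$ is proper and $\Sigma$ is connected, Morse theory shows that there are none once $\Sigma\not\subset\{r\ge R\}$.
Thus $\Sigma$ has a finite number $m\ge1$ of ends, all of them annuli.
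Along the gradient lines of $r$, the function $q=r|\nabla^\Sigma r|$ satisfies $d(q^2)/d(r^2)=1+o(1)$, so $|\nabla^\Sigma r|\to1$.
It follows that the level curves of $r$ in an end, rescaled to the unit sphere, are simple closed curves whose geodesic curvature tends to zero.
Their pointed limits are great circles.
Distinct great circles cross, and a simple closed curve cannot wind several times along one great circle.
Hence each level curve is $C^2$-close to a great circle traversed once.

With respect to $g$, each level curve therefore has length $(2\pi+o(1))r$ and total geodesic curvature $2\pi+o(1)$ in $\Sigma$.
Let $e\le2-m$ be the Euler characteristic of $\Sigma$.
By the Gauss--Bonnet theorem,
\[
\kappa(R):=\int_{\Sigma\setminus\{r>R\}}K\longrightarrow2\pi(e-m)\le4\pi(1-m).
\]
Let $f=2-\log r/\log R$ for $R\le r\le R^2$, extended by $1$ inside and by $0$ outside.
As $R\to\infty$,
\[
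\int_\Sigma|\nabla^\Sigma f|^2\to0,\qquad\int_\Sigma Kf^2=-\int_R^{R^2}\kappa(r)\,(f^2)'(r)\,dr\to2\pi(e-m).
\]
Inequality \eqref{stable} and the DEC now give $m=1$ and $\chi=0$.

Since $h=-k|_{T\Sigma}$, the Euclidean second fundamental form is $O(r^{-1-\tau})$.
Integrating along gradient lines and level curves, we see that the Euclidean normal converges at the rate $r^{-\tau}$.
We rotate the coordinates so that its limit is $\partial_3$.
Then $x_3=O(r^{1-\tau})$ on $\Sigma$, and the projection of the end to $\R^2$ is a proper local diffeomorphism of degree one.
So the end is a graph with $w=O_2(\rho^{1-\tau})$.
\end{proof}

\section{Marginally outer trapped graphs}\label{B:graphs}

\begin{proof}[Proof of Proposition \ref{P:graphs}]
Rescale all lengths by $1/s$ and set $\varepsilon=s^{-\tau}$.
On $\{r\ge\frac18\}$ we then have $g-\delta=O_2(\varepsilon r^{-\tau})$ and $k=O_1(\varepsilon r^{-1-\tau})$, and $w=O_2(\varepsilon\rho^{1-\tau})$ for $\rho\ge\frac12$.
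Here and below, constants do not depend on $s$.
The expansion of a graph in this region has the form
\[
\theta[v]=-\mathsf a^{\alpha\beta}(x,v,\partial v)\,\partial_\alpha\partial_\beta v+\mathsf b(x,v,\partial v).
\]
For $|p|\le1$, the coefficients $\mathsf a(x,x_3,p)$ and $\mathsf b(x,x_3,p)$ satisfy
\begin{equation}\label{coefficients}
\begin{gathered}
|\mathsf a-\delta|+|\partial_p\mathsf a|\le C(\varepsilon r^{-\tau}+|p|),\\
|\partial_{(x,x_3)}\mathsf a|+|\mathsf b|+|\partial_p\mathsf b|+r|\partial_{(x,x_3)}\mathsf b|\le C\varepsilon r^{-1-\tau}.
\end{gathered}
\end{equation}

We use the weighted Sobolev spaces $W^{l,4}_{-\sigma}(\R^2)$ with norm
\[
\|f\|^4=\sum_{j\le l}\int_{\R^2}|\partial^jf|^4\langle x\rangle^{4(j+\sigma)-2}\,dx,
\]
and we set
\[
X=\R\log\langle x\rangle\oplus W^{2,4}_{-\tau/2},\qquad Y=W^{0,4}_{-2-\tau/2}.
\]
For $\eta\in W^{2,4}_{-\tau/2}$, the Sobolev inequality gives $|\eta|+\langle x\rangle|\partial\eta|\le C\|\eta\|\langle x\rangle^{-\tau/2}$.
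By \cite{McOwen}, the Euclidean Laplacian $\Delta_0$ maps $W^{2,4}_{-\tau/2}$ isomorphically onto the functions in $Y$ with integral zero.
Since $\int\Delta_0\log\langle x\rangle=2\pi$, the map $\Delta_0:X\to Y$ is an isomorphism.

Let $v_0=1+\zeta w$.
For $\rho\ge1$ we have $\theta[v_0]=\theta[w+1]-\theta[w]$.
Hence \eqref{coefficients} gives $|\theta[v_0]|\le C\varepsilon\langle x\rangle^{-2-\tau}$ on $\R^2$, and $\|\theta[v_0]\|_Y\le C\varepsilon$.

Now let $v=v_0+\psi$ with $\|\psi\|_X\le\beta$, where $\beta$ is small.
Then $\{x_3\ge v\}\subset\{r\ge\frac14\}$ and $|\partial v|\le C(\varepsilon+\beta)\langle x\rangle^{-\tau}$.
By \eqref{coefficients}, the linearization $\theta'[v]$ satisfies
\begin{align*}
|\theta'[v]\phi+\Delta_0\phi|\le{}&C(\varepsilon+\beta)\langle x\rangle^{-\tau}|\partial^2\phi|\\
&+C(\varepsilon+\beta)\langle x\rangle^{-\tau}\big(|\partial^2v|+\langle x\rangle^{-1}\big)\big(|\partial\phi|+\langle x\rangle^{-1}|\phi|\big).
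\end{align*}
The factor $\langle x\rangle^{-\tau}$ absorbs both the logarithmic growth of $\phi$ and the weight $\tau/2$.
Thus $\|\theta'[v]\phi+\Delta_0\phi\|_Y\le C(\varepsilon+\beta)\|\phi\|_X$.

Fix $\beta$ small, and then take $\varepsilon$ and $\lambda\ge0$ small.
The map
\[
\psi\longmapsto\Delta_0^{-1}\big(\theta[v_0+\psi]+\Delta_0\psi+\lambda\langle x\rangle^{-4}\big)
\]
is a contraction of the ball $\{\|\psi\|_X\le\beta\}$.
Its fixed point $\psi=a\log\langle x\rangle+\eta$ depends continuously on $\lambda$ and satisfies $|\eta|\le\frac14$.
The function $v=v_0+\psi$ solves $\theta[v]=-\lambda\langle x\rangle^{-4}$.

By elliptic regularity, $v$ is smooth.
On the disc $B(x,\rho/2)$ with $\rho$ large, we have $v=O(\rho^{1-\tau})$, and the scale invariant $C^{0,1/2}$ norm of $\partial v$ is bounded by the Sobolev inequality.
By \eqref{coefficients}, the corresponding norms of $\mathsf a(x,v,\partial v)$ and $\mathsf b(x,v,\partial v)$ are $O(1)$ and $O(\rho^{-1-\tau})$.
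Schauder estimates give (c).
Scaling back gives (a) and (b).
\end{proof}

\end{document}
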